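\documentclass[]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{cite}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}

\newenvironment{claimpf}{\begin{proof}\renewcommand{\qedsymbol}{$\diamond$}}{\end{proof}}

\newcommand{\F}{\mathbb{F}}
\newcommand{\ld}{\operatorname{ld}}
\newcommand{\AI}{\operatorname{AI}}

\begin{document}
\title{Subexponential learning and algebraic immunity of formulas over the full binary basis}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F$ be a Boolean formula with $L$ leaves in which each gate may compute any function of two inputs. We study how quickly such a formula can be learned from examples, and show that formulas of linear, and slightly superlinear, size in $n$ variables can be learned under every distribution in time $2^{o(n)}$. The reason is that $F$ is always equivalent to a decision list whose tests are polynomials over $\F_2$ of degree $L/2^{\Omega((\log L)^{1/3})}$. No polynomial saving in this degree is possible: we prove that the largest algebraic immunity of a read-once formula in $n$ variables is $n/2^{(\log n)^{1/2+o(1)}}$.
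\end{abstract}

\section{Introduction}\label{sec:intro}

A \emph{formula over the full binary basis} is a rooted binary tree whose leaves are labelled by variables and whose internal nodes, the \emph{gates}, are labelled by Boolean functions of two inputs. Its \emph{size} is its number of leaves. If neither parity nor its complement is used as a gate, then it is a \emph{De Morgan formula}. A basic question about any class of Boolean functions is how long it takes to learn an unknown member of the class from examples~\cite{Val}. For formulas the problem is the following.

\begin{quote}
\textsc{Formula Learning}\\
\textbf{Instance:} Examples $(x,f(x))$, where $f$ has a formula of size at most $L$, and the points $x\in\{0,1\}^n$ are drawn independently from an unknown distribution.\\
\textbf{Task:} With high probability, find a hypothesis that has small error under the same distribution.
\end{quote}

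Storing the examples in a table solves the problem in time about $2^n$, and polynomial time is impossible under standard cryptographic assumptions~\cite{KV}. For De Morgan formulas one can do much better than the table. Such a formula is the sign of a real polynomial of degree $O(\sqrt L)$, as conjectured by O'Donnell and Servedio~\cite{OS} and proved by means of quantum algorithms~\cite{ACRSZ,Rei}. Linear programming, used as in~\cite{KS}, then gives the following.

\begin{theorem}[\cite{OS,ACRSZ,Rei}]\label{thm:demorgan}
De Morgan formulas of size $L$ in $n$ variables can be learned in time $n^{O(\sqrt L)}$.
\end{theorem}
(Here and below, running times omit a polynomial dependence on the accuracy and confidence parameters.)

Parity gates defeat this method, since no space of real functions of dimension less than $2^{n/2}$ contains a sign representation of every parity~\cite{For}. Parities themselves are learned by Gaussian elimination, but a conjunction has full degree over $\F_2$. To our knowledge it has been open whether formulas that mix the two kinds of gate can be learned in time $2^{o(n)}$, even when $L=O(n)$. We show that they can. The proof gives a structure theorem for all such formulas, and we show that the bound in this theorem is best possible up to a factor $L^{o(1)}$.

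\subsection{Preliminaries}

Logarithms are to base $2$. We identify a function $\{0,1\}^n\to\F_2$ with the multilinear polynomial that represents it, and put $\deg 0=-\infty$. Sums and products of functions are taken in $\F_2$. Thus $\deg(gh)\le\deg g+\deg h$.

From now on \emph{formula} means formula over the full binary basis, and $|F|$ is the size of $F$. It costs nothing to be more generous, so we allow each leaf to be labelled by an arbitrary affine function of the variables. The two constants are regarded as formulas of size $0$. A formula is \emph{read-once} if its leaves are labelled by distinct variables, possibly negated. A \emph{subformula} consists of a node and everything below it, and the size of a gate is the size of its subformula.

A gate that depends on both of its inputs $u,v$ computes $u+v+c$ or $(u+a)(v+b)+c$, where $a,b,c$ are constants. The constants $a$ and $b$ can be absorbed into the inputs, and all other gates can be eliminated. We therefore assume that every gate is a \emph{sum gate} $u+v+c$ or a \emph{product gate} $uv+c$. Replacing a subformula $G$ of $F$ by a constant and simplifying leaves a formula of size at most $|F|-|G|$.

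The \emph{formal degree} $D(G)$ is $1$ if $G$ is a leaf, the sum of the formal degrees of the inputs at a product gate, and their maximum at a sum gate. Clearly $\deg G\le D(G)\le|G|$.

Let $Z\subseteq\{0,1\}^n$ be non-empty, and for a polynomial $h$ let $Z_h=\{x\in Z: h(x)=1\}$. We say that $h$ \emph{fixes $f$ on $Z$} if $Z_h$ is non-empty and $f$ is constant on $Z_h$. The \emph{cost} of doing so is $\deg h$. Two observations will be used throughout.

\begin{fact}\label{fact:cost}
If a formula $G$ takes the value $b$ somewhere on $Z$, then $G+b+1$ fixes $G$ to the value $b$, at cost at most $|G|$. Costs add: if $h$ fixes $f$ on $Z$ and $h'$ fixes $f'$ on $Z_h$, then $hh'$ fixes both $f$ and $f'$ on $Z$.
\end{fact}

\subsection{Decision lists and algebraic immunity}\label{subsec:lists}

Decision lists were introduced by Rivest~\cite{Riv}, and Bshouty~\cite{Bsh} used them to learn DNF formulas in subexponential time. We take the tests to be polynomials. A \emph{decision list of degree $d$} for $f$ is a sequence $(h_1,b_1),\dots,(h_r,b_r)$ with $\deg h_i\le d$ and $b_i\in\F_2$, such that each $x$ satisfies $h_i(x)=1$ for some $i$, and $f(x)=b_i$ for the first such $i$. The \emph{list degree} $\ld(f)$ is the least $d$ for which such a list exists.

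\begin{proposition}\label{prop:list}
We have $\ld(f)\le d$ if and only if $f$ can be fixed on every non-empty set at cost at most $d$.
\end{proposition}

\begin{proof}
Given a list and a set $Z$, the first test that does not vanish on $Z$ fixes $f$ on $Z$. For the converse, start with $Z=\{0,1\}^n$, append to the list a polynomial $h$ that fixes $f$ on $Z$ together with the resulting value, and repeat with $Z\setminus Z_h$.
\end{proof}

The least cost of fixing $f$ on the whole cube is the \emph{algebraic immunity} $\AI(f)$. Equivalently, it is the least degree of a non-zero $h$ with $hf=0$ or $h(f+1)=0$. In particular $\AI(f)\le\ld(f)$. This parameter measures resistance to the algebraic attacks of Courtois and Meier~\cite{CM,MPC}, and there has been much interest in functions of large algebraic immunity that are cheap to evaluate. Majority has algebraic immunity $\lceil n/2\rceil$~\cite{DMS}, but its known formulas have more than quadratic size (see~\cite{Ser}). The sum of monomials of degrees $1,2,\dots,a$ in disjoint variables has algebraic immunity $a$ and size $a(a+1)/2$~\cite{MJSC}. We know of no earlier construction of subquadratic size. In the other direction, there are classical superlinear lower bounds for particular functions, majority among them~\cite{FMP}, but they use other properties of those functions.

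The closest earlier work on learning is as follows. Servedio and Tan~\cite{ST} turned Ne\v{c}iporuk's lower bound method into a distribution-free algorithm for formulas of size $n^{1.99}$, which takes time $2^{n-n^{\Omega(1)}}$ in a model with queries. Kabanets, Koroth, Lu, Myrisiotis and Oliveira~\cite{KKLMO} obtained time $2^{O(n/\log n)}$ for De Morgan formulas of size $n^{1.99}$ with parities at the leaves. In their class no parity gate lies above a product gate.

\subsection{Main Results and Organization}

Our structure theorem is the following.

\begin{theorem}\label{thm:main}
Every formula of size at most $L$ has a decision list of degree
\[
O\Bigl(L\big/2^{(\log L)^{1/3}/12}\Bigr).
\]
\end{theorem}

The implied constant does not depend on the number of variables. Put $\tau(n)=2^{(\log n)^{1/3}/25}$, and note that this grows faster than every power of $\log n$.

\begin{theorem}\label{thm:learn}
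Formulas of size at most $n\,\tau(n)$ in $n$ variables can be learned from random examples, under every distribution, in time $2^{O(n/\tau(n))}$.
\end{theorem}

In view of Theorem~\ref{thm:demorgan}, one might expect that the degree in Theorem~\ref{thm:main} can be lowered to $L^{1-c}$ for some $c>0$. This is false, even for read-once formulas and even for the first test in the list.

\begin{theorem}\label{thm:readonce}
The largest algebraic immunity of a read-once formula in $n$ variables is at least $n/2^{O(\sqrt{\log n\log\log n})}$ and at most $n/2^{\Omega(\sqrt{\log n})}$.
\end{theorem}

Theorems~\ref{thm:main} and~\ref{thm:readonce} together show that the formula size needed for a given algebraic immunity is almost linear, but not within polylogarithmic factors of linear.

\begin{corollary}\label{cor:immunity}
The least size of a formula of algebraic immunity at least $a$ lies between $a\,2^{\Omega((\log a)^{1/3})}$ and $a\,2^{O(\sqrt{\log a\log\log a})}$.
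\end{corollary}

Section~\ref{sec:lists} contains the proof of Theorem~\ref{thm:main}. In Section~\ref{sec:learn} we describe how to learn a decision list of small degree and deduce Theorem~\ref{thm:learn}. Section~\ref{sec:readonce} gives the construction and the upper bound that make up Theorem~\ref{thm:readonce}.

\section{Decision lists of small degree}\label{sec:lists}

In this section we prove Theorem~\ref{thm:main} by repeatedly improving the trivial bound $\ld(F)\le|F|$. There are two ways to fix a subformula. Fact~\ref{fact:cost} lets us choose its value, at a cost comparable to its size. A bound on the list degree is cheaper, but gives no control over the value. We use the second way on at most four fifths of a suitable subformula, chosen so that, whatever values result, only a small part of the remainder must be fixed in the first way.

We begin with formulas that have no sum gates. A \emph{certificate} for a function $\Phi$ at a point $y$ is a set $C$ of coordinates such that $\Phi(y')=\Phi(y)$ whenever $y'$ agrees with $y$ on $C$. The weights in the next proof are those used in the study of the quantum query complexity of read-once formulas~\cite{BS,ACRSZ}.

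\begin{proposition}\label{prop:split}
Let $\Phi(y_1,\dots,y_m)$ be a read-once formula of size $m$ with no sum gates. There is a partition of $\{1,\dots,m\}$ into sets $I_0$ and $I_1$ such that every point $y$ has a certificate $C$ with $|C\cap I_{\Phi(y)}|\le\sqrt m$.
\end{proposition}

\begin{proof}
We construct positive weights $w_0(i),w_1(i)$ with $w_0(i)w_1(i)=1$ such that every $y$ has a certificate $C$ satisfying
\[
\sum_{i\in C}w_{\Phi(y)}(i)\le\sqrt m .
\]
We may then take $I_1=\{i:w_1(i)\ge1\}$ and $I_0=\{i:w_0(i)>1\}$.

For $m=1$ let both weights be $1$. Adding $1$ to a formula only exchanges the roles of $w_0$ and $w_1$, so suppose $\Phi=\Phi_1\Phi_2$, where $\Phi_j$ has size $m_j$. Take the weights for $\Phi_j$ given by induction, multiply $w_1$ by $\sqrt{m_j/m}$, and multiply $w_0$ by $\sqrt{m/m_j}$. If $\Phi(y)=1$, the union of the certificates for the two factors has weight at most $(m_1+m_2)/\sqrt m=\sqrt m$. If $\Phi(y)=0$, the certificate for a vanishing factor $\Phi_j$ has weight at most $\sqrt{m_j}\sqrt{m/m_j}=\sqrt m$.
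\end{proof}

Call a pair $(\varepsilon,S)$ \emph{admissible} if $\ld(F)\le\varepsilon|F|+S$ for every formula $F$.

\begin{lemma}\label{lem:step}
Let $0<\varepsilon\le1$, $S\ge1$ and $q=16/\varepsilon$. If $(\varepsilon,S)$ is admissible, then so is $(9\varepsilon/10,\;q^{7\log q}S)$.
\end{lemma}

\begin{proof}
Put $\varepsilon'=9\varepsilon/10$ and $S'=q^{7\log q}S$. We show by induction on $L=|F|$ that $F$ can be fixed on any non-empty set $Z$ at cost at most $\varepsilon'L+S'$. For $L\le S'$ this follows from Fact~\ref{fact:cost}, so let $L>S'$.

A \emph{reduction} is a polynomial $h$ with $Z_h\ne\emptyset$, together with a formula $F'$ that agrees with $F$ on $Z_h$, such that
\[
|F'|<L\qquad\text{and}\qquad\deg h\le\varepsilon'(L-|F'|).
\]
It is enough to find a reduction, since we can then apply the induction hypothesis to $F'$ and $Z_h$ and add the costs. Fixing a subformula $G$ at cost at most $\varepsilon'|G|$ gives a reduction.

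There are two easy situations. First, a subformula $G$ with $D(G)\le\varepsilon|G|/2$ is fixed cheaply enough by $G$ or by $G+1$. Second, suppose a product gate $G$ has an input $G_1$ with $|G_1|\le\varepsilon|G|/2$. If $G_1=1$ throughout $Z$, we replace $G_1$ by $1$ at no cost. Otherwise we fix $G_1$ to $0$ at cost at most $|G_1|$, and this fixes all of $G$, as in Subbotovskaya's argument~\cite{Sub}. Hence we may assume that
\begin{enumerate}
\setlength{\itemsep}{0pt}
\item[(a)] $D(G)>\varepsilon|G|/2$ for every subformula $G$; and
\item[(b)] both inputs of every product gate $G$ have size greater than $\varepsilon|G|/2$.
\end{enumerate}

Let $\gamma=1/(5\log q)$. Choose a subformula $G$ that maximizes $D(G)/|G|^{1-\gamma}$, and let $N=|G|$. Comparing $G$ with $F$ and using (a), we find
\[
N^\gamma\ge\frac{D(G)}{N^{1-\gamma}}\ge\frac{D(F)}{L^{1-\gamma}}\ge\frac{\varepsilon}{2}L^\gamma\ge\frac{L^\gamma}{q}.
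\]
Since $\log q\ge4$, it follows that
\begin{equation}\label{eq:large}
N\ge q^{-5\log q}L\ge q^{2\log q}S\ge q^5S.
\end{equation}

Let $t=N/q^3$, so $t\ge1$. We descend from the root of $G$ as follows. At a subformula of size at most $t$ we stop, and call it a \emph{block}. At a product gate of size greater than $t$ we enter both inputs. At a sum gate of size greater than $t$ we enter one input of largest formal degree, and put the other aside.

Let $H_1,\dots,H_m$ be the blocks. Together with the $m-1$ product gates that we passed, they form a binary tree $T$. Above each node $v$ of $T$ there is a chain of sum gates, possibly empty, which leads to the parent of $v$ in $T$ or ends at the root of $G$. Let the \emph{offset} $O_v$ be the sum of the subformulas put aside along this chain and the constants of its gates. Then $O_v$ is a formula, and $G$ is computed by evaluating $T$ with $O_v$ added to the value at each node $v$. By construction,
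\begin{equation}\label{eq:parts}
D(G)=\sum_{i=1}^mD(H_i)\qquad\text{and}\qquad N=\sum_{i=1}^m|H_i|+\sum_{v\in T}|O_v|.
\end{equation}

\begin{claim}\label{claim:few}
The number of blocks satisfies $m\le q^4/8$.
\end{claim}

\begin{claimpf}
We may assume $m\ge2$. Each block, with the chain above it and the subformulas put aside there, forms an input of a product gate of size greater than $t$. These $m$ inputs are disjoint, and by (b) each has size greater than $\varepsilon t/2$. Thus $m\le2N/(\varepsilon t)=q^4/8$.
\end{claimpf}

\begin{claim}\label{claim:mass}
The blocks have total size at least $2N/5$.
\end{claim}

\begin{claimpf}
By Claim~\ref{claim:few} and (a), the blocks of size at most $N/q^5$ contribute at most $N/(8q)=\varepsilon N/128\le D(G)/64$ to the first sum in~\eqref{eq:parts}. Any other block $H$ has $(N/|H|)^\gamma\le q^{5\gamma}=2$, so the choice of $G$ gives
\[
D(H)\le D(G)\Bigl(\frac{|H|}{N}\Bigr)^{1-\gamma}\le 2D(G)\frac{|H|}{N}.
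\]
Summing over the blocks and dividing by $D(G)$, we get $63/64\le2\sum_i|H_i|/N$.
\end{claimpf}

\begin{claim}\label{claim:fix}
The subformula $G$ can be fixed on $Z$ at cost at most $\varepsilon'N$.
\end{claim}

\begin{claimpf}
Using the admissibility of $(\varepsilon,S)$ and Proposition~\ref{prop:list}, fix the $2m-1$ offsets one after another. On the set that remains, $G=\Phi(H_1,\dots,H_m)$ for a read-once formula $\Phi$ with no sum gates. Let $I_0,I_1$ be the partition given by Proposition~\ref{prop:split}. By Claim~\ref{claim:mass} there is $b$ with $\sum_{i\in I_b}|H_i|\ge N/5$. Using admissibility again, fix every block $H_i$ with $i\notin I_b$, and let $Z'$ be the resulting non-empty set. We have fixed fewer than $3m$ formulas, and by~\eqref{eq:parts} their total size is at most $4N/5$. The cost so far is at most $4\varepsilon N/5+3mS$.

If $G$ never takes the value $b$ on $Z'$, then it is already fixed. Otherwise choose $x\in Z'$ with $G(x)=b$. Let $C$ be a certificate for $\Phi$ at $(H_1(x),\dots,H_m(x))$ with $|C\cap I_b|\le\sqrt m$, and put
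\[
h=\prod_{i\in C\cap I_b}\bigl(H_i+H_i(x)+1\bigr).
\]
Then $\deg h\le t\sqrt m$ and $x\in Z'_h$. On $Z'_h$, every block indexed by $C$ has the same value as at $x$, since the blocks outside $I_b$ are constant on $Z'$. Hence $G=b$ on $Z'_h$.

Finally, Claim~\ref{claim:few} and~\eqref{eq:large} give
\[
3mS\le\frac{3N}{8q}\le\frac{\varepsilon N}{20}\qquad\text{and}\qquad t\sqrt m\le\frac{N}{\sqrt8\,q}\le\frac{\varepsilon N}{20},
\]
so the total cost is at most $9\varepsilon N/10$.
\end{claimpf}

Claim~\ref{claim:fix} provides the required reduction.
\end{proof}

The structure theorem is obtained by iterating the lemma.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The pair $(1,1)$ is admissible by Fact~\ref{fact:cost}. When $\varepsilon=(9/10)^i$ we have $\log q\le i+4$. So $j$ applications of Lemma~\ref{lem:step} give an admissible pair $((9/10)^j,S_j)$ with
\[
\log S_j\le7\sum_{i=0}^{j-1}(i+4)^2\le3(j+4)^3 .
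\]
For large $L$, take $j=\lfloor(\frac16\log L)^{1/3}\rfloor-4$. Then $S_j\le\sqrt L$, and every formula of size at most $L$ has list degree at most $(9/10)^jL+\sqrt L$. The stated bound follows because $6^{-1/3}\log(10/9)>1/12$.
\end{proof}

\section{The learning algorithm}\label{sec:learn}

Rivest's algorithm searches through all possible tests, and there are far too many polynomials of degree $d$ for that. However, a decision list of polynomials is a nested difference of linear subspaces, and these can be learned by the closure method of Helmbold, Sloan and Warmuth~\cite{HSW}. We give the short argument in full.

We work in the online model, where the learner receives points $x$ in an arbitrary order, predicts $f(x)$, and is then told the correct value.

\begin{proposition}\label{prop:online}
Let $M=\sum_{i\le d}\binom ni$. There is a deterministic online algorithm that makes at most $2M^2$ mistakes on any function $f$ with $\ld(f)\le d$, and takes time polynomial in $n$ and $M$ for each point.
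\end{proposition}

\begin{proof}
Let $\phi(x)\in\F_2^M$ list the values at $x$ of all monomials of degree at most $d$. The polynomials of degree at most $d$ are the linear functions of $\phi(x)$, and $\phi(x)\ne0$ because of the constant monomial. Let $Z_0=\{0,1\}^n$, let $V_0$ be the span of $\phi(Z_0)$, and define
\begin{align*}
V_{i+1}&=\operatorname{span}\{\phi(y): y\in Z_i,\ f(y)\not\equiv i \pmod 2\},\\
Z_{i+1}&=\{x\in Z_i:\phi(x)\in V_{i+1}\}.
\end{align*}
Then $V_i$ is the span of $\phi(Z_i)$ for every $i$, so $V_0\supseteq V_1\supseteq\cdots$.

Suppose $V_i\ne0$. By Proposition~\ref{prop:list}, some polynomial of degree at most $d$ fixes $f$ on $Z_i$, say to the value $b$. The corresponding linear function is non-zero on $V_i$, but vanishes at $\phi(y)$ whenever $y\in Z_i$ and $f(y)\ne b$. If $j\in\{i,i+1\}$ is congruent to $b$ modulo $2$, then it vanishes on $V_{j+1}$, and hence on $V_{i+2}$. Thus $\dim V_{i+2}<\dim V_i$, and so $V_{2M}=0$.

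The learner keeps subspaces $U_1,U_2,\dots$, all initially zero. Given $x$, it finds the least $i\ge0$ with $\phi(x)\notin U_{i+1}$ and predicts $i\bmod2$. After a mistake, it replaces $U_{i+1}$ by the span of $U_{i+1}$ and $\phi(x)$.

We check that $U_j\subseteq V_j$ for all $j$ at all times. If this holds when $x$ arrives, then $\phi(x)\in V_j$ for $1\le j\le i$, so $x\in Z_i$. A mistake means that $f(x)\not\equiv i\pmod2$, and therefore $\phi(x)\in V_{i+1}$, as needed. Every mistake increases $\sum_j\dim U_j$, and this sum is at most $2M^2$. Each step is carried out by Gaussian elimination.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:learn}]
Write $\tau=\tau(n)$. By Theorem~\ref{thm:main} there is a constant $c$ such that every formula of size at most $n\tau$ has list degree at most $d=\lceil cn/\tau^{13/12}\rceil$. For large $n$,
\[
\log M\le d\log(3n/d)=O\bigl(n\tau^{-13/12}\log\tau\bigr)=O(n/\tau).
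\]
An online algorithm that makes at most $B$ mistakes yields a learning algorithm for every distribution, with error $\eta$ and failure probability $\delta$, at an overhead polynomial in $B$, $1/\eta$ and $\log(1/\delta)$~\cite{Lit}. Apply this to Proposition~\ref{prop:online}.
\end{proof}

One consequence concerns weak pseudorandom functions, which must look random to an observer who sees their values at random points. Boneh, Ishai, Passel\`egue, Sahai and Wu~\cite{BIPSW} give candidates that have circuits of size $O(n)$ and are conjectured to be secure against time $2^{\Omega(n)}$. A random function cannot be predicted from $2^{o(n)}$ uniform examples. So Theorem~\ref{thm:learn} shows that no such candidate can have formulas of size $n(\log n)^{O(1)}$, even if the leaves are affine functions that depend on the key.

\section{Read-once formulas}\label{sec:readonce}

In this section we prove Theorem~\ref{thm:readonce}, beginning with the construction. It alternates between products, which raise the degree, and sums, which turn degree into algebraic immunity. A product collapses when one factor is fixed to $0$, so we protect each factor by adding to it a smaller formula of large algebraic immunity.

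We need a little linear algebra. The \emph{leading form} of a non-zero polynomial is the sum of its monomials of largest degree. Call a family of non-zero polynomials \emph{reduced} if their leading forms are linearly independent. Equivalently, the degree of every non-empty sum of members is the largest degree of a term. Given reduced families in disjoint sets of variables, the products of one member from each family again form a reduced family, since leading forms multiply.

Every space of polynomials has a reduced basis: choose a basis for its elements of degree at most $0$, extend it to those of degree at most $1$, and so on. We also use the standard fact that, for any two chains of subspaces of a finite-dimensional vector space, there is a basis such that each subspace in either chain is spanned by part of the basis. Applying this to the chains $\{h:\deg h\le i\}$ and $\{h:\deg hf\le j\}$, where $i,j\ge-1$, gives the following.

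\begin{fact}\label{fact:basis}
For every function $f$, the space of all polynomials in its variables has a reduced basis such that the non-zero products $\beta f$, for $\beta$ in the basis, also form a reduced family.
\end{fact}

Let $\lambda$ be a positive integer, to be chosen later, and define
\[
\rho(f)=\min_{h\ne0}\bigl(\lambda\deg h+\max\{\deg h,\deg hf\}\bigr).
\]
This is large when $f$ has large degree, and keeps it after multiplication by any non-zero polynomial of small degree. Note that $\rho(f+1)=\rho(f)$, and that a single variable has $\rho=\AI=1$. The first inequality below is well known, and the role of degree in the algebraic immunity of sums has been studied by M\'eaux~\cite{Mea}.

\begin{lemma}\label{lem:operations}
Let $f$ and $g$ be functions of disjoint sets of variables.
\begin{enumerate}
\setlength{\itemsep}{0pt}
\item[(i)] $\AI(f+g)\ge\AI(f)$ and $\rho(f+g)\ge\rho(f)$.
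\item[(ii)] $\rho(fg)\ge\min\{\rho(f)+\rho(g),\ \lambda\AI(f),\ \lambda\AI(g)\}$.
\item[(iii)] The sum of $\lambda$ copies of $f$ in disjoint sets of variables has algebraic immunity at least $\rho(f)/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), given $h\ne0$, assign values to the variables of $g$ so that $h$ remains non-zero. No degree increases, and $f+g$ becomes $f$ or $f+1$.

For (ii), let $h\ne0$. We may assume that $\deg h$ is less than both $\AI(f)$ and $\AI(g)$. Expand $h$ in products of the bases given by Fact~\ref{fact:basis} for $f$ and for $g$, and let $\beta\beta'$ be a term that occurs. Then $\deg h\ge\deg\beta+\deg\beta'$. In particular $\deg\beta<\AI(f)$, so $\beta f\ne0$. Since $(\beta f)(f+1)=0$, we have $\deg\beta f\ge\AI(f)>\deg\beta$. The same holds for $\beta'$ and $g$. The non-zero terms in the resulting expansion of $hfg$ belong to a reduced family, so $\deg hfg\ge\deg\beta f+\deg\beta'g$. Therefore
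\begin{align*}
\lambda\deg h+\deg hfg&\ge(\lambda\deg\beta+\deg\beta f)+(\lambda\deg\beta'+\deg\beta'g)\\
&\ge\rho(f)+\rho(g).
\end{align*}

For (iii), let $r=\rho(f)$. Suppose that $h\ne0$, that $\deg h<r/2$, and that the sum is constant on the set where $h=1$. Consider the subspace
\[
U=\{p:\deg p<r/2\text{ and }\deg pf<r/2\}
\]
of polynomials in the variables of $f$. By the definition of $\rho$, every non-zero member of $U$ has degree greater than $r/(2\lambda)$. If we assign values to the variables of all copies but one, then $h$ becomes a polynomial $p$ with $pf\in\{0,p\}$, and so $p\in U$.

Extend a reduced basis of $U$ to a basis of all polynomials, and expand $h$ in products of $\lambda$ basis elements, one for each copy. By the previous paragraph, only basis elements from $U$ occur in each position. These products form a reduced family and have degree greater than $r/2$. Hence $\deg h>r/2$, a contradiction.
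\end{proof}

\begin{proposition}\label{prop:construction}
For every integer $K\ge1$ there is a read-once formula of size at most $24\cdot2^K\cdot4^{\sqrt{K\log 5K}}$ with algebraic immunity at least $2^K$.
\end{proposition}

\begin{proof}
Let $\ell=1+\lceil\sqrt{K\log5K}\rceil$ and $\lambda=2^\ell$. We define read-once formulas $A_k$, for all integers $k$, and $B_k$, for $k\ge0$. Each of $B_0$ and $A_k$ with $k\le0$ is a single variable. For $k\ge0$, let $B_{k+1}$ be the product of two copies of $B_k+A_{k+1-\ell}$. For $k\ge1$, let $A_k$ be the sum of $\lambda$ copies of $B_{k+1}$. All copies use new variables. As $\ell\ge2$, the definition is not circular. Lemma~\ref{lem:operations} and induction give $\rho(B_k)\ge2^k$ and $\AI(A_k)\ge2^k$.

Let $a_k=|A_k|/2^k$. From $|B_{k+1}|=2(|B_k|+|A_{k+1-\ell}|)$ we obtain
\[
\frac{|B_{k+1}|}{2^{k+1}}=1+\sum_{j=0}^k\frac{|A_{j+1-\ell}|}{2^j}\le3+\frac2\lambda\sum_{i=1}^{k+1-\ell}a_i ,
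\]
and hence $a_k\le6\lambda+4\sum_{i=1}^{k+1-\ell}a_i$ for $k\ge1$. It follows that $a_k\le6\lambda(5K)^{k/(\ell-1)}$ for $1\le k\le K$. Indeed, the sum is empty when $k<\ell$, and otherwise induction gives
\[
a_k\le6\lambda(1+4K)(5K)^{k/(\ell-1)-1}.
\]
Taking $k=K$ and substituting the value of $\ell$ yields the stated size.
\end{proof}

We turn to the upper bound. In a read-once formula, fixing one subformula places no restriction on the subformulas disjoint from it, and this allows a more efficient version of Lemma~\ref{lem:step}.

Let $H$ be a subformula of $F$. At each gate on the path from the root of $F$ down to $H$, consider the size of the input that the path enters, divided by the size of the gate. Let $\sigma(H)$ be the product of these ratios over the sum gates, and $\pi(H)$ their product over the product gates. Thus $\sigma(H)\pi(H)=|H|/|F|$.

\begin{proposition}\label{prop:paths}
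Let $F$ be a read-once formula, let $s>0$, and let $F'$ be obtained by assigning values to some of the variables. If every unassigned leaf $H$ has $\sigma(H)\le s$, or if every unassigned leaf $H$ has $\pi(H)\le s^2$, then $\AI(F')\le s|F|$.
\end{proposition}

\begin{proof}
Write $G'$ for the function computed by a subformula $G$ after the assignment. In the first case we have $\deg G'\le s|G|/\sigma(G)$ for every $G$. This holds at the leaves. At a sum gate the bound equals the bound for either input, and at a product gate it equals the sum of the two. Hence $\deg F'\le s|F|$, which is enough.

For the second case, let $r_b(f)$ be the least size of a certificate at a point where a non-constant function $f$ has the value $b$. Put $\nu(f)=\sqrt{r_0(f)r_1(f)}$, and put $\nu(f)=0$ if $f$ is constant. Then $\AI(f)\le\nu(f)=\nu(f+1)$. For $f$ and $g$ in disjoint variables,
\begin{equation}\label{eq:nu}
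\nu(fg)^2\le\nu(f)^2+\nu(g)^2\qquad\text{and}\qquad\nu(f+g)\le\nu(f)+\nu(g).
\end{equation}
Both are clear if $f$ or $g$ is constant. Otherwise let $(a,b)$ and $(a',b')$ be the values of $(r_0,r_1)$ for $f$ and $g$. Then $\nu(fg)^2\le\min\{a,a'\}(b+b')\le ab+a'b'$. For the sum, we may add constants so that $a\le b$ and $a'\le b'$, and then
\[
\nu(f+g)^2\le(a+a')\min\{a'+b,\ a+b'\}\le ab+a'b'+2aa'\le\bigl(\nu(f)+\nu(g)\bigr)^2 .
\]

We deduce that $\nu(G')\le s|G|/\sqrt{\pi(G)}$ for every $G$. This holds at the leaves. The bounds for the inputs add up to the bound for $G$ at a sum gate, and their squares do so at a product gate, so~\eqref{eq:nu} applies. At the root we obtain $\nu(F')\le s|F|$.
\end{proof}

\begin{lemma}\label{lem:rostep}
Let $0<\varepsilon\le1$, $S\ge1$ and $q=16/\varepsilon$. If $\AI(F)\le\varepsilon|F|+S$ for all read-once formulas $F$, then $\AI(F)\le5\varepsilon|F|/8+q^5S$ for all read-once formulas $F$.
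\end{lemma}

\begin{proof}
We use induction on $L=|F|$, and may assume $L>q^5S$. Suppose some product gate $G$ has an input of size at most $\varepsilon|G|/2$. This input is not constant, so it can be fixed to $0$ by a polynomial in its own variables, at cost at most $\varepsilon|G|/2$. What remains is a constant or a read-once formula in at most $L-|G|$ other variables, and induction applies. So we may assume that condition (b) from the proof of Lemma~\ref{lem:step} holds.

Let $t=L/(2q^3)$, so $t\ge1$. Call a product gate \emph{large} if its size exceeds $t$, and let $p$ be the number of large gates. Consider $F$ and the $2p$ inputs of the large gates. Up to a constant, each of these is a sum of one or more terms, and each term is a leaf or has a product gate at its root. An input that contains a large gate has one as a term, so at least $p$ of the inputs contain none. These are disjoint and have size greater than $\varepsilon t/2$. Thus $p\le2L/(\varepsilon t)=q^4/4$.

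In each of the $2p+1$ sums, collect the terms of size at most $t$ into \emph{groups} of size at most $2t$, so that all groups but at most one have size greater than $t$. Rearrange the sum gates so that each group is a subformula. Every leaf lies in exactly one group, and the number of groups is at most $L/t+2p+1\le q^4$.

A group $H$ has $\sigma(H)\pi(H)\le2t/L=q^{-3}$, so $\sigma(H)\le1/q$ or $\pi(H)\le1/q^2$. One of these two conditions holds for groups of total size at least $L/2$, and hence for all their leaves. Fix each of the other groups by a polynomial in its own variables, at total cost at most $\varepsilon L/2+q^4S$. The effect on $F$ is the same as that of assigning suitable values to their variables. By Proposition~\ref{prop:paths}, the function that remains can be fixed at cost at most $L/q$. Therefore
\[
\AI(F)\le\frac{\varepsilon L}{2}+q^4S+\frac Lq\le\frac{\varepsilon L}{2}+\frac{2L}{q}=\frac{5\varepsilon L}{8}.\qedhere
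\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:readonce}]
For the lower bound, take the largest $K$ for which the size bound in Proposition~\ref{prop:construction} is at most $n$. Then $K\ge\log n-O(\sqrt{\log n\log\log n})$. By Lemma~\ref{lem:operations}(i), adding the unused variables to the formula does not decrease its algebraic immunity.

For the upper bound, start with $\varepsilon=S=1$ and apply Lemma~\ref{lem:rostep} $j$ times. Since $\log q\le i+4$ when $\varepsilon=(5/8)^i$, every read-once formula in $n$ variables has algebraic immunity at most $(5/8)^jn+2^{3(j+4)^2}$. For large $n$, take $j=\lfloor(\frac16\log n)^{1/2}\rfloor-4$.
\end{proof}

\section{Conclusion}

We have shown that every formula over the full binary basis has a decision list whose degree is sublinear in its size, and hence that formulas of size up to $n\,2^{(\log n)^{1/3}/25}$ can be learned in time $2^{o(n)}$. For the algebraic immunity of read-once formulas, the saving over the size is $2^{(\log L)^{1/2+o(1)}}$. For general formulas we have only placed the exponent of $\log L$ between $1/3$ and $1/2$, and it would be interesting to know its value. The loss in our proof comes from the search for the subformula $G$ in Lemma~\ref{lem:step}.

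Two further directions seem natural. One is to allow gates with three or more inputs, for which Proposition~\ref{prop:split} would need a replacement. The other is to learn formulas of size $L$ in time $n^{L^{1-c}}$ for some $c>0$. By Theorem~\ref{thm:readonce}, this cannot be achieved by a better bound on the list degree in terms of $L$.

\end{document}
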